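\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\len}{\mathop{\rm len}\nolimits}
\newcommand{\ex}{\mathop{\rm ex}\nolimits}
\newcommand{\slack}{\mathop{\rm slack}\nolimits}
\newcommand{\mst}{\mathop{\rm mst}\nolimits}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\epsilon}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent {\bf Proof:~}}{$\Box$ \medskip}
\newenvironment{restated}[1]{\medskip\noindent{\bf Theorem~\ref{#1}}~\it}{\par\medskip}

\begin{document}

\begin{center}
{\Large Polynomial Time Approximation Scheme

for Orienteering in Planar and Minor-Free Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\bf Abstract:}
For every fixed $\eps>0$, we give a polynomial time algorithm which takes a
planar graph with edge lengths and vertex prizes, two vertices $s,t$ and a
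budget $B$, and finds an $s$-$t$ walk of length at most $B$ collecting at least
$1-\eps$ times the optimal prize. To our knowledge, this is the first
approximation scheme for orienteering in planar graphs, where the best previous
factor was the $2+\eps$ known for all graphs. The algorithm is deterministic. A
randomized version works in every class of graphs excluding a fixed minor. Both
rest on a reduction, valid in every graph, from orienteering to collecting a
given prize with a constant number of walks of nearly minimum total length.

\noindent
{\bf Key words:} Orienteering, planar graphs, minor-free graphs, distance
layers, separating cycles, approximation scheme.

\section{Introduction}
\label{sec-intro}

Orienteering \cite{GLV87} is a basic problem in vehicle routing. An instance
consists of an undirected graph $G$ with edge lengths and nonnegative vertex
prizes, vertices $s$ and $t$, and a budget $B$. The goal is to find a walk from
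$s$ to $t$ of length at most $B$ which maximizes the total prize of the visited
vertices, each prize being counted once. We denote the maximum by $\OPT$. The
versions with free end vertices reduce to this one by trying all choices.

For arbitrary graphs, Blum et al.\ show that the problem is APX-hard and give a
$4$-approximation when the last vertex is free \cite{BCK07}. Bansal et al.\
obtain the factor $3$ with both ends prescribed \cite{BBCM04}, and Chekuri,
Korula and P\'al improve it to $2+\eps$ \cite{CKP12}.

More is known for special metrics. Chen and Har-Peled give a polynomial time
approximation scheme (PTAS) in Euclidean spaces of fixed dimension \cite{CH08},
and Gottlieb, Krauthgamer and Rika give a faster one \cite{GKR22}. Ren and
Salavatipour give a quasi-polynomial time scheme for doubling metrics and an
exact algorithm for bounded treewidth \cite{RS25}. For planar and minor-free
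graphs, recent progress concerns the problems in which the prize is prescribed
and the length is minimized. Cohen-Addad gives quasi-polynomial time schemes for
such problems \cite{Coh22}, and Le gives randomized PTASes for $k$-MST, $k$-TSP
and $k$-stroll \cite{Le26}. These results do not by themselves give a scheme for
orienteering. A walk of length $(1+\eps)B$ may lose almost all of its prize when
it is shortened to $B$, because most of $B$ may be spent just on getting from
$s$ to $t$. We know of no factor better than $2+\eps$ for orienteering in planar
graphs. Our main result is the following.

\begin{theorem}
For every fixed $\eps>0$, there is a deterministic polynomial time algorithm
which given an orienteering instance on a planar graph, finds an $s$-$t$ walk of
length at most $B$ and prize at least $(1-\eps)\OPT$. For every fixed $h$ and
$\eps>0$, there is a randomized polynomial time algorithm which does the same,
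with high probability, on $K_h$-minor-free graphs.
\label{theo-1}
\end{theorem}
Lengths and prizes may be given in binary. The Hamiltonian cycle problem is
NP-complete for planar graphs \cite{GJT76}, so there is no fully polynomial time
scheme unless P$=$NP.

Our approach comes from the branch-decomposition algorithms of Gu and Xu
\cite{GX14}, which build on \cite{GT11,KT16}. They divide a planar graph into
layers by the distance from a root and look for a short cycle separating each
far component from the root. If there is one, they cut there and treat the two
sides independently. If there is none, many disjoint paths cross the layers and
give a cylinder minor. We apply this alternative to an unknown optimal solution
instead of the graph. A cut is good if the solution crosses it only a few times,
since a dynamic program can then guess the crossings. If a range of layers has
no good cut, the solution crosses these layers many times, and a small fraction
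of the length spent there pays for simplifying the solution.

The budget leaves little room for such payments. As in
\cite{BBCM04,BCK07,CH08}, we divide the optimal walk into $O(1/\eps)$ sections
of small prize and replace one section by a shortest path. This saves only the
{\em excess} of that section, which is its length minus the distance between its
ends. All errors must be charged to the excess. For a single section, the layers
around its first vertex are suitable \cite{BCK07}. However, another section may
cross the same layers arbitrarily often even if it is a shortest path, and the
sections cannot be optimized separately because they compete for the same
prizes. Euclidean algorithms avoid this difficulty because a segment crosses a
hyperplane at most once.

Our main new step is to show that, after a small part of the prize is given up,
the sections fall into groups of pieces with two properties. Different groups
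collect their prizes in disjoint vertex sets which can be guessed, and all
pieces of one group are nearly monotone in the layers of one root. This reduces
orienteering to the {\em $p$-route problem}: given at most $p$ pairs of vertices
$(x_j,y_j)$, integer prizes in unary and a quota $k$, find an $x_j$-$y_j$ walk
for each $j$ so that the walks together collect prize at least $k$ and their
total length is minimum.

\begin{theorem}
For every $\eps>0$ there are $p$ and $\delta>0$ such that, in any graph $G$, an
orienteering solution of prize at least $(1-\eps)\OPT$ can be computed in
polynomial time with calls to a $(1+\delta)$-approximation algorithm for the
$p$-route problem on $G$.
\label{theo-2}
\end{theorem}

In planar graphs we solve the $p$-route problem by a second use of the
alternative above, this time with separating cycles and the down paths of
\cite{GX14,KT16}.

\begin{theorem}
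For fixed $p$ and $\delta>0$, the $p$-route problem on planar graphs has a
deterministic polynomial time $(1+\delta)$-approximation algorithm.
\label{theo-3}
\end{theorem}

For minor-free graphs we use the embedding theorem of Le, who treats the case of
one walk \cite{Le26}. The extension to $p$ walks needs only standard tools.

\begin{theorem}
For fixed $h$, $p$ and $\delta>0$, the $p$-route problem on $K_h$-minor-free
graphs has a randomized polynomial time $(1+\delta)$-approximation algorithm.
\label{theo-4}
\end{theorem}
Theorem~\ref{theo-1} is a consequence of these three theorems. In the randomized
case, each call is repeated until all calls succeed together with high
probability. The planar case does not depend on \cite{Le26}.

Section~\ref{sec-prel} fixes the notation. Sections~\ref{sec-alg1},
\ref{sec-alg2} and \ref{sec-alg3} contain the proofs of Theorems~\ref{theo-2},
\ref{theo-3} and \ref{theo-4}, and Section~\ref{sec-con} lists some remaining
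questions.

\section{Preliminaries}
\label{sec-prel}

The input graph $G$ is simple and connected, has $n\geq 3$ vertices and has
positive integer edge lengths. (Edges of length zero can be contracted.) We
write $d(u,v)$ for the distance in $G$, $\pi(v)$ for the prize of $v$ and
$\pi(Y)$ for the total prize of a vertex set $Y$. We assume $d(s,t)\leq B$. A
vertex set is {\em connected} if it induces a connected subgraph, and two
disjoint sets are {\em adjacent} if an edge joins them. The set of vertices
outside $Y$ with a neighbor in $Y$ is $N(Y)$. We write $x^+$ for $\max\{x,0\}$.

A {\em route} is a sequence of vertices $R=(v_0,\dots,v_q)$, $q\geq 0$. Its
{\em steps} are the pairs $(v_{i-1},v_i)$, its length is
$\len(R)=\sum_i d(v_{i-1},v_i)$ and its prize is
$\pi(R)=\pi(\{v_0,\dots,v_q\})$. Its {\em interior prize} is
$\pi(\{v_1,\dots,v_{q-1}\})$. A {\em subroute} is a contiguous subsequence.
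Routes and walks can be converted into each other without increasing the length
or decreasing the prize, so either may be used in both problems.

The {\em excess} of $R$ and its {\em slack} with respect to a vertex $r$ are
\[
\ex(R)=\len(R)-d(v_0,v_q),\qquad
\slack_r(R)=\len(R)-|d(r,v_q)-d(r,v_0)|.
\]
Both are nonnegative, and $\slack_{v_0}(R)=\ex(R)$. A route of small slack moves
almost monotonically through the distance layers around $r$.

\begin{lemma}
If $R'$ is a subroute of $R$, then $\ex(R')\leq\ex(R)$ and
$\slack_r(R')\leq\slack_r(R)$. If $R$ visits $v$ and $w$, then
$d(v,w)\leq|d(r,v)-d(r,w)|+\slack_r(R)$.
\label{lem-sub}
\end{lemma}
\begin{proof}
Write $R$ as the concatenation of $R_1,R',R_2$. By the triangle inequality, the
term subtracted from the length in either definition is larger for $R$ than for
$R'$ by at most $\len(R_1)+\len(R_2)$. This gives the first statement. For the
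second, take a subroute $R'$ with ends $v$ and $w$ and use
$d(v,w)\leq\len(R')$.
\end{proof}

\section{Algorithm for orienteering}
\label{sec-alg1}

We first show that the error in the $p$-route problem can be made proportional
to the slack instead of the length. The argument extends that of \cite{BCK07}
from one route to $p$ routes; a similar division into windows is used in
\cite{GKR22}.

\begin{lemma}
Fix $p$ and $\eta>0$, and let $\delta=\eta/(p+1)$. Given a feasible instance of
the $p$-route problem and a vertex $r$, we can compute in polynomial time, with
calls to a $(1+\delta)$-approximation algorithm for the $p$-route problem on
$G$, a solution whose length is at most
$\sum_j\len(Q_j)+\eta\sum_j\slack_r(Q_j)$ for every solution $(Q_j)_j$.
\label{lem-slack}
\end{lemma}
\begin{proof}
Let $f(v)=d(r,v)$ and order the vertices as $v_1,\dots,v_n$ by nondecreasing
$f$. Routes can be reversed, so we assume $f(x_j)\leq f(y_j)$ for all $j$. A
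{\em slab} is an interval of the order.

The algorithm finds a cheapest sequence of transitions between states
$(i,(z_j)_j,\kappa)$. Here the first $i$ vertices have been handled, route $j$
currently ends at $z_j$, and $\kappa\leq\pi(V(G))$ is the prize credited so far.
The sequence starts at $(0,(x_j)_j,0)$ and ends at some $(n,(y_j)_j,\kappa)$
with $\kappa\geq k$. A transition chooses a slab $Y=\{v_{i+1},\dots,v_{i'}\}$, a
set $J$ of indices, vertices $a_j,b_j\in Y$ for $j\in J$ and an integer
$0\leq\kappa'\leq\pi(Y)$, with $\kappa'=0$ if $J=\emptyset$. It calls the
approximation algorithm on the pairs $(a_j,b_j)$ with quota $\kappa'$, all
prizes outside $Y$ being set to zero. For $j\in J$ it extends route $j$ by the
step $(z_j,a_j)$ and the returned route to $b_j$. The cost is the added length,
and $\kappa'$ is added to $\kappa$. The slabs of a sequence are disjoint, so no
prize is credited twice and the output is a solution.

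Now fix a solution $(Q_j)_j$. Give each step $(u,v)$ the weight
$d(u,v)-f(v)+f(u)\geq 0$. The weights on $Q_j$ sum to $\slack_r(Q_j)$. A step
$(v_a,v_b)$ with $b<a$ {\em descends over} the gaps of the order between $v_b$
and $v_a$, and its weight is at least $2(f(v_a)-f(v_b))$. Cut the order at every
gap over which no step descends. Each $Q_j$ visits the resulting slabs in
increasing order and meets each of them in at most one subroute.

Let $Y$ be one of these slabs, let $\sigma_Y$ be the total weight of the steps
with both ends in $Y$, and let $h_Y=\max_Y f-\min_Y f$. Every gap inside $Y$ is
descended over by a step, and both ends of that step are in $Y$. Hence
$h_Y\leq\sigma_Y/2$. The at most $p$ subroutes in $Y$ therefore have total
length at most $\sigma_Y+ph_Y\leq(p+1)\sigma_Y$. Consider the transition given
by the ends and the prize of these subroutes. The routes returned in it are
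longer than the subroutes by at most $\delta(p+1)\sigma_Y=\eta\sigma_Y$ in
total. The steps between slabs are paid for exactly. Summing over $Y$ gives the
lemma.
\end{proof}

For $0<\eps<1$ we use the constants
\[
\mu=\lceil 4/\eps\rceil,\quad \rho=\mu^2,\quad M=4\mu^2(\mu+1)^{\rho},\quad
p=M+\mu,\quad \eta=\frac{1}{2p(5\rho+1)}.
\]
Set to zero the prize of every $v$ with $d(s,v)+d(v,t)>B$. The largest remaining
prize $\pi_{\max}$ is at most $\OPT$, and we may assume it is positive. Replace
each $\pi(v)$ by $\lfloor \mu n\pi(v)/\pi_{\max}\rfloor$. In the original units,
any route loses at most $\pi_{\max}/\mu\leq\OPT/\mu$ by this rounding. From now
on $\pi$ and $\OPT$ refer to the rounded prizes, and it is enough to collect
$(1-3/\mu)\OPT$.

Take an optimal route whose interior vertices are distinct from each other and
from $s$ and $t$. Mark its two ends. Scan the interior and mark a vertex
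whenever the prize seen after the previous mark, including that vertex, exceeds
$\OPT/\mu$. The marks divide the route into at most $\mu$ {\em sections}, each
of interior prize at most $\OPT/\mu$. Let $\xi$ be the largest excess of a
section. Replace one section of excess $\xi$ by a single step and call the
resulting route $P$. Then
\begin{equation}
\len(P)\leq B-\xi,\qquad \pi(P)\geq(1-1/\mu)\OPT,
\label{eq-P}
\end{equation}
and every section of $P$ has excess at most $\xi$. Scan $P$ again with the
threshold $\OPT/M$. The marks of the two scans together divide $P$ into at most
$p$ {\em pieces}, each of interior prize at most $\OPT/M$. A {\em run} is a
sequence of consecutive pieces within one section. We also regard a run as a
subroute of $P$.

Let $\hat\xi=0$ if $\xi=0$, and otherwise let $\hat\xi$ be the least power of
two which is at least $\xi$. Thus $\xi\leq\hat\xi\leq 2\xi$. The {\em lens} of a
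piece $Q$ with ends $x$ and $y$ is
\[
L(Q)=\{v\in V(G)\mid d(x,v)+d(v,y)\leq d(x,y)+\hat\xi\}.
\]
It depends only on $x$, $y$ and $\hat\xi$, and it contains every vertex of $Q$
since $\ex(Q)\leq\hat\xi$. For $v\in L(Q)$, {\em diverting $Q$ through $v$}
means replacing $Q$ by $(x,v,y)$. This increases the length by at most
$\hat\xi$. Two pieces, possibly equal, {\em conflict} if their lenses intersect.

The next lemma says that small slack passes along conflicts, with few
exceptions. Its starting point, that two shortest paths which meet twice are
monotone for the same distance function in between, is also used for the
disjoint shortest paths problem \cite{BNRZ23,Loc21}.

\begin{lemma}
Let $I$ be a run with $\slack_r(I)\leq\sigma$ and let $A$ be a section. There
are at most four {\em exceptional} pieces and a run $J$ in $A$ such that
\begin{enumerate}
\item[(1)] $J$ is empty or $\slack_r(J)\leq\sigma+5\hat\xi$; and
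\item[(2)] if a piece $Q$ of $A$ conflicts with a piece $Q'$ of $I$ and neither
is exceptional, then $Q$ belongs to $J$.
\end{enumerate}
\label{lem-transfer}
\end{lemma}
\begin{proof}
Consider the conflicting pairs $(Q,Q')$ with $Q$ in $A$ and $Q'$ in $I$. Choose
such a pair $(Q_1,Q_1')$ with $Q_1$ as early as possible in $A$. Among the pairs
with $Q\neq Q_1$ and $Q'\neq Q_1'$, choose $(Q_2,Q_2')$ with $Q_2$ as late as
possible. The chosen pieces are the exceptional ones. If one of the two choices
is impossible, the lemma holds with $J$ empty. Otherwise let $J$ consist of the
pieces strictly between $Q_1$ and $Q_2$. Then (2) holds by the two choices.

Suppose that $J$ is not empty. Take $v\in L(Q_1)\cap L(Q_1')$ and
$w\in L(Q_2)\cap L(Q_2')$. In $A$, divert $Q_1$ through $v$ and $Q_2$ through
$w$. The new route has excess at most $3\hat\xi$. It has a subroute $J^*$ which
consists of $v$, then $J$, then $w$. By Lemma~\ref{lem-sub},
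\[
\len(J^*)\leq d(v,w)+3\hat\xi.
\]
Separately, in $I$ divert the distinct pieces $Q_1'$ and $Q_2'$ through $v$ and
$w$. The new route has slack at most $\sigma+2\hat\xi$ and visits $v$ and $w$.
By Lemma~\ref{lem-sub},
\[
d(v,w)\leq|d(r,v)-d(r,w)|+\sigma+2\hat\xi.
\]
Hence $\slack_r(J)\leq\slack_r(J^*)\leq\sigma+5\hat\xi$.
\end{proof}

For a set of pieces, a {\em group} is a connected component of the graph on this
set whose edges are the conflicts. We obtain good groups by applying the region
growing argument to runs. The number of runs involved does not depend on $M$,
which is why the exceptional pieces are affordable.

\begin{lemma}
We can discard pieces of total interior prize at most $2\OPT/\mu$ so that for
every group $\mathcal K$ of the remaining pieces, there is a vertex $r$ with
$\slack_r(Q)\leq(5\rho+1)\hat\xi$ for all $Q\in\mathcal K$.
\label{lem-group}
\end{lemma}
\begin{proof}
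Fix a section $A$ and let $r$ be its first vertex. Put $\mathcal I_0=\{A\}$. For
$0\leq i<\rho$, apply Lemma~\ref{lem-transfer} to every run in $\mathcal I_i$
and every section, and obtain $\mathcal I_{i+1}$ by adding the nonempty
resulting runs to $\mathcal I_i$. Since $\slack_r(A)=\ex(A)\leq\hat\xi$,
induction shows that $\mathcal I_i$ has at most $(\mu+1)^i$ runs, each of slack
at most $(5i+1)\hat\xi$ with respect to $r$. Discard all exceptional pieces of
these applications. Their number is at most
$\sum_{i<\rho}4\mu(\mu+1)^i\leq 4(\mu+1)^\rho$.

Let $\mathcal X_i$ be the set of pieces in the runs of $\mathcal I_i$. The
$\rho$ sets $\mathcal X_{i+1}\setminus\mathcal X_i$ are disjoint, and so are the
interiors of distinct pieces. Hence for some index $i=i(A)<\rho$, the pieces of
$\mathcal X_{i+1}\setminus\mathcal X_i$ have total interior prize at most
$\OPT/\rho$. Discard these pieces too, and put $\mathcal X(A)=\mathcal X_{i(A)}$.

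Do this for every section, each time starting from the full set of pieces. The
total interior prize discarded is at most
\[
\mu\left(4(\mu+1)^\rho\,\frac{\OPT}{M}+\frac{\OPT}{\rho}\right)
=\frac{2\OPT}{\mu}.
\]
Suppose that a remaining piece $Q$ conflicts with a remaining piece of
$\mathcal X(A)$. By Lemma~\ref{lem-transfer}(2), $Q\in\mathcal X_{i(A)+1}$, and
since $Q$ was not discarded, $Q\in\mathcal X(A)$. Therefore a group containing a
piece of $A$ is contained in $\mathcal X(A)$. By Lemma~\ref{lem-sub}, the first
vertex of $A$ is a suitable $r$ for this group.
\end{proof}

The algorithm tries all possibilities for the marks and the discarded pieces.

\medskip
\noindent{\bf Procedure} Orienteer\\
{\bf Input:} An orienteering instance with rounded prizes.\\
{\bf Output:} An $s$-$t$ route of length at most $B$ and prize at least
$(1-3/\mu)\OPT$.
\begin{enumerate}
\item Enumerate a sequence of marks $s=z_0,z_1,\dots,z_q=t$ with $q\leq p$, a
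value $\hat\xi\leq 2B$ which is zero or a power of two, and a subset of the
pairs $(z_{i-1},z_i)$ to be kept. Perform Steps 2--4 for each choice.
\item Compute the lenses and the groups of the kept pairs. The {\em territory}
of a group is the union of its lenses with the marks removed.
\item Enumerate, for each group, a vertex $r$ and an integer quota not exceeding
the prize of its territory. Apply Lemma~\ref{lem-slack} to the pairs of the
group, with all prizes outside its territory set to zero.
\item For each choice in Step 3, concatenate the returned routes in the order of
the marks, using a single step for each pair that is not kept.
\item Output a route of largest prize among those constructed which have length
at most $B$.
\end{enumerate}

We restate Theorem~\ref{theo-2} and complete its proof.

\begin{restated}{theo-2}
For every $\eps>0$ there are $p$ and $\delta>0$ such that, in any graph $G$, an
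orienteering solution of prize at least $(1-\eps)\OPT$ can be computed in
polynomial time with calls to a $(1+\delta)$-approximation algorithm for the
$p$-route problem on $G$.
\end{restated}
\begin{proof}
Take $p$ and $\eta$ as above and $\delta=\eta/(p+1)$. Procedure Orienteer makes
$n^{O(p)}\log(B+2)$ choices, so it runs in polynomial time.

Consider the choice of the marks of $P$, the correct $\hat\xi$, and the pieces
and roots given by Lemma~\ref{lem-group}. For each group let the quota be the
total interior prize of its pieces. These interiors are disjoint and lie in the
territory, so the pieces form a solution of the instance in Step 3. Replacing a
discarded piece by a single step does not increase the length. By
Lemmas~\ref{lem-slack} and \ref{lem-group} and by (\ref{eq-P}), the constructed
route has length at most
\[
\len(P)+\eta\,p\,(5\rho+1)\hat\xi=\len(P)+\hat\xi/2\leq B.
\]
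Lenses from different groups are disjoint, so the territories are disjoint. They
also avoid the marks. The prize of the route is thus at least the prize of the
marks plus the sum of the quotas. This is at least
$\pi(P)-2\OPT/\mu\geq(1-3/\mu)\OPT$. Together with the rounding, we lose a
fraction at most $4/\mu\leq\eps$ of the optimal prize.
\end{proof}

\section{Algorithm for planar graphs}
\label{sec-alg2}

The proof of Theorem~\ref{theo-3} has three steps.
\begin{enumerate}
\item[(s1)] We triangulate $G$ and define separating cycles for all distances
from a root.
\item[(s2)] We show that the triangulation can be divided recursively into
blocks made of a few down paths and a few parts of these cycles. The down paths
are short in total, and outside them an optimal solution has few vertices in
each block.
\item[(s3)] We search all such divisions by dynamic programming, treating the
down paths as contracted.
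\end{enumerate}
The charging in (s2) is modeled on the dark points of Mitchell's guillotine
subdivisions \cite{Mit99}. The use of fences attached to the current boundary is
suggested by algorithms for independent sets of rectangles \cite{GKM22,Mit21}.
The recursion follows the tripod construction of Dujmovi\'c et al.\
\cite{DJM20} and the connected partitions which go back to Andreae \cite{And86}.

\subsection{Review on layers and separating cycles}
\label{sec-rev}

Let $\Lambda$ be the total length of $G$. Add edges of length $\Lambda$ to make
$G$ a plane triangulation, and let $\hat G$ be its barycentric subdivision. Thus
$\hat G$ is a simple plane triangulation with one vertex for each vertex, edge
and face. These three kinds of vertices get the {\em cost} $c(v)$ equal to $0$,
the length of the edge, and $\Lambda$, respectively. New vertices have prize
zero. An edge $\{u,v\}$ of $\hat G$ gets length $(c(u)+c(v))/2$. The length of a
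walk between two original vertices is then the sum of the costs of its vertices,
counted with repetition. Distances between original vertices are unchanged, so
it suffices to solve the $p$-route problem on $\hat G$.

Fix an original vertex $r$. Let $b(v)$ be the least cost of a path from $r$ to
$v$, both ends included, and let $a(v)=b(v)-c(v)$. Fix a tree of such cheapest
paths. The path from $v$ to $r$ in this tree is the {\em down path} of $v$. The
parent $u$ of $v$ satisfies $b(u)=a(v)$, and every neighbor $u$ of $v$ satisfies
$b(u)\geq a(v)$. For a real {\em level} $\lambda>0$ put
\[
R_\lambda=\{v\mid b(v)<\lambda\},\quad
V_\lambda=\{v\mid a(v)<\lambda\leq b(v)\},\quad
U_\lambda=\{v\mid a(v)\geq\lambda\}.
\]
The set $R_\lambda$ is connected, contains $r$ and is not adjacent to
$U_\lambda$. Every vertex of $V_\lambda$ has its parent in $R_\lambda$. For a
component $D$ of $\hat G[U_\lambda]$, we call $N(D)\subseteq V_\lambda$ the
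{\em contour} around $D$ at level $\lambda$. There are $O(n^2)$ distinct
contours. The sets $D$, taken over all levels, are pairwise nested or disjoint.
They play the role of the nodes of the layer tree in \cite{GX14}.

\begin{lemma}
(1) Every contour induces a cycle. (2) For every vertex set $S$ and level
$\lambda$, we have $\sum_D(|N(D)\cap S|-2)^+\leq|S\cap V_\lambda|$, where $D$
ranges over the components of $\hat G[U_\lambda]$.
\label{lem-contour}
\end{lemma}
\begin{proof}
(1) The neighbors of a vertex $x\in N(D)$ form a cycle which meets both $D$ and
$R_\lambda$. This cycle passes through $N(D)$ at least twice, so $x$ has two
neighbors in $N(D)$. Hence $\hat G[N(D)]$ contains a cycle. Let $\Gamma$ be a
shortest one. If some $y\in N(D)$ were not on $\Gamma$, then $D\cup\{y\}$,
$R_\lambda$ and three paths partitioning $\Gamma$ would form a $K_5$ minor. So
$\Gamma=\hat G[N(D)]$.

(2) Let $D_1,\dots,D_q$ be the components with a positive term, and assume
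$q\geq 1$. Let $Y=S\cap V_\lambda$. Contract $R_\lambda$ and each $D_i$, and
consider the simple bipartite planar graph between these $q+1$ vertices and $Y$.
By Euler's formula, $|Y|+\sum_i|N(D_i)\cap S|\leq 2(|Y|+q+1)-4$, which implies
the claim.
\end{proof}

We also need Sperner's lemma in the following form.

\begin{lemma}
Let the vertices of a plane triangulation be colored with $1,2,3$. Suppose that
a cycle is partitioned into three nonempty paths, the $i$th of which has color
$i$ throughout. Then each side of the cycle contains a face with all three
colors.
\label{lem-sperner}
\end{lemma}

\subsection{Algorithm for Theorem~\ref{theo-3}}
\label{sec-newalg}

Let $m\geq 3$ be an integer. A {\em segment} is a possibly empty subpath of a
down path. A {\em block} is a nonempty vertex set $Z$ together with a set of
disjoint connected subsets of $Z$, called its {\em nodes}, such that
\begin{itemize}
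\item $Z$ is the union of three segments, at most three single vertices, and at
most six sets each of which is a contour or a subpath of a contour; and
\item the nodes are some of the components of the union of the three segments,
and at most $6m$ single vertices of $Z$ outside the segments.
\end{itemize}
There are $n^{O(m)}$ blocks and they can be listed in $n^{O(m)}$ time. For a
connected set $\nu$, let $\mst(\nu)$ be the minimum length of a spanning tree of
$\hat G[\nu]$.

\begin{lemma}
For every $S\subseteq V(\hat G)$, there is a sequence of connected blocks
$Z_0=\{r\},Z_1,Z_2,\dots$ partitioning $V(\hat G)$ such that
\begin{enumerate}
\item[(a)] for each $i$, every component of $\hat G-(Z_0\cup\dots\cup Z_i)$ is
adjacent to at most three of $Z_0,\dots,Z_i$;
\item[(b)] the nodes of the blocks cover $S$, and every node meets $S$; and
\item[(c)] the sum of $\mst(\nu)$ over all nodes $\nu$ is at most
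$3c(S)/(m-2)$.
\end{enumerate}
\label{lem-blocks}
\end{lemma}
\begin{proof}
We add blocks one at a time. Let $X$ be the union of the blocks so far. We keep
the invariant that $X$ is connected and that the blocks adjacent to any one
component of $\hat G-X$ are at most three and are pairwise adjacent. It holds
for $X=Z_0$.

{\em The potential.} A contour $\Gamma=N(D)$ is {\em intact} if it avoids $X$,
and {\em broken} otherwise. If it is intact, then $D$ avoids $X$ as well,
because $X$ is connected and contains $r\notin D$. An intact contour is
{\em light} if it has fewer than $m$ vertices of $S$. The {\em arcs} of a broken
contour are the paths that form $\Gamma-X$. Define
\[
\phi(\Gamma)=
\begin{cases}
(|\Gamma\cap S|-2)^+ & \mbox{if $\Gamma$ is intact,}\\
\sum_{\alpha\ {\rm arc\ of}\ \Gamma}(|\alpha\cap S|-m)^+ & \mbox{if $\Gamma$ is broken.}
\end{cases}
\]
Let $\phi_\lambda$ be the sum of $\phi(\Gamma)$ over the contours at level
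$\lambda$, and let $\Phi=\int_0^\infty\phi_\lambda\,d\lambda$. By
Lemma~\ref{lem-contour}(2),
$0\leq\Phi\leq\int_0^\infty|S\cap V_\lambda|\,d\lambda=c(S)$. Since
$(x-m)^++(y-m)^+\leq(x+y-m)^+$ for $x,y\geq0$, no $\phi(\Gamma)$ increases when
$X$ grows.

A vertex $u\in\Gamma\setminus X$ is {\em deep on $\Gamma$} in two cases. Either
$\Gamma$ is intact and not light, or $\Gamma$ is broken and the arc of $u$ has
at least $m$ vertices of $S$ on each side of $u$. In both cases, adding to $X$
any set that contains $u$ lowers $\phi(\Gamma)$ by at least $m-2$. If $\Gamma$
is broken and $u$ is not deep on it, then $u$ and one side of its arc form a
path which is adjacent to $X$ and has at most $m$ vertices of $S$. We call this
path a {\em fence} of $u$.

{\em Connections to $X$.} Fix a component $C$ of $\hat G-X$. A vertex is
{\em enclosed} if it belongs to a set $D$ whose contour is intact and light. For
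each $v\in C$ we define a connected set $W(v)\subseteq C$ adjacent to $X$.

Suppose first that $v$ is not enclosed, and let $v=u_0,u_1,\dots$ be its down
path. For $i\geq 1$ and $\lambda\in(a(u_i),b(u_i)]$, the vertices
$u_0,\dots,u_{i-1}$ lie in one component $D$ of $\hat G[U_\lambda]$, and
$u_i\in N(D)$. Take the first $i\geq 1$ such that either $u_i\in X$, or $u_i$ is
not deep on this contour for some $\lambda\in(a(u_i),b(u_i)]$. Such an $i$
exists because $r\in X$. In the second case the contour is broken, since
otherwise it would be light and $v$ would be enclosed. Let $W(v)$ consist of
$v$, the segment $u_1,\dots,u_{i-1}$, and in the second case a fence of $u_i$.

Suppose next that $v$ is enclosed. Take the largest set $D$ containing $v$ whose
contour is intact and light, and let $\lambda$ be a level of $D$. No vertex
$v'\in N(D)$ is enclosed. Indeed, a set $D'$ at level $\lambda'$ containing $v'$
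has $\lambda'\leq a(v')<\lambda$, so it contains $D\cup\{v'\}$, and by the
choice of $D$ its contour is not both intact and light. Choose any $v'\in N(D)$
and put $W(v)=N(D)\cup W(v')$.

These sets have three properties.
\begin{enumerate}
\item[(I)] If $v\in C$ has a neighbor in $X$, then $v$ is not enclosed, so
$v\in W(v)$.
\item[(II)] If $u,v\in C$ are adjacent, then $W(u)\cup W(v)$ is connected. This
is clear if neither is enclosed. If $v$ is enclosed with largest set $D$, then
either $u\in D$ and both sets contain $N(D)$, or $u\in N(D)$ and both sets
contain $u$.
\item[(III)] $W(v)$ has at most $2m$ vertices of $S$ outside its segment
$\sigma$, and adding $W(v)$ to $X$ lowers $\Phi$ by at least $(m-2)c(\sigma)$.
For the latter, the intervals $(a(u),b(u)]$, $u\in\sigma$, are disjoint and have
total length $c(\sigma)$. At each level in the interval of $u$, the vertex $u$
is deep on a contour.
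\end{enumerate}

{\em The next block.} Let $A_1,\dots,A_q$, $1\leq q\leq 3$, be the blocks
adjacent to $C$. Color $A_i$ with $i$, and give each $v\in C$ a color $i$ such
that $W(v)$ is adjacent to $A_i$. We claim that some clique $T$ of $q$ vertices
meets $C$ and has all $q$ colors.

For $q=1$ take a vertex of $C$. For $q=2$ take an edge with two colors on a path
from $A_1$ to $A_2$ through $C$. Let $q=3$. Extend $A_1,A_2,A_3$ to connected
sets $A_1',A_2',A_3'$ which partition $V(\hat G)\setminus C$, and color $A_i'$
with $i$. The $A_i$ are connected and pairwise adjacent, so they contain a cycle
as in Lemma~\ref{lem-sperner}. Hence two distinct faces have all three colors.
If both avoided $C$, we could put a new vertex in each of them and join it to
the three corners. These two vertices and $C$ would form a $K_{3,3}$ minor with
$A_1',A_2',A_3'$ in a planar graph. So one of the two faces meets $C$, and the
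claim holds.

Let $Z=\bigcup_{v\in T\cap C}W(v)$. By (II), $Z$ is connected. It is adjacent to
each $A_i$: the vertex of color $i$ in $T$ is either in $C$, and we use the
definition of the colors, or in $A_i$, and we use (I). Every component $C'$ of
$\hat G[C]-Z$ is adjacent to $Z$. If $q=3$, then $C'$ is not adjacent to all of
$A_1,A_2,A_3$, since these three sets, $Z$ and $C'$ would form a $K_5$ minor.
Thus adding $Z$ preserves the invariant, and repeating this step gives (a).

The nodes of $Z$ are the components of the union of its segments which meet $S$,
and the remaining vertices of $Z\cap S$ as single vertices. By (III) this
defines a block. The block $Z_0$ has the node $\{r\}$ if $r\in S$ and no node
otherwise. So (b) holds. The length of a segment is at most its cost, and by
(III) each of the at most three segments of $Z$ has cost at most $1/(m-2)$ times
the decrease of $\Phi$ caused by $Z$. The total decrease is at most $c(S)$,
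which gives (c).
\end{proof}

We now describe the dynamic program. We may assume that there are exactly $p$
pairs, by adding copies of the pair $(x_1,x_1)$. Attach new pendant vertices
$x_j'$ and $y_j'$ to $x_j$ and $y_j$ by edges of length zero. They are not
considered part of $\hat G$.

A {\em state} consists of at most three disjoint blocks and a component $C$ of
the graph obtained by deleting them from $\hat G$. Its {\em boundary nodes} are
the nodes of these blocks and the $2p$ pendant vertices. The {\em top state} has
no block and $C=V(\hat G)$. A {\em sketch} for a state consists of disjoint
connected subsets of $C$, called {\em inner nodes}, and edge multisets
$F_1,\dots,F_p$. Each edge must join an inner node to a different inner or
boundary node. Viewing $F_j$ as a multigraph on the nodes, we require that
\begin{enumerate}
\item[(A)] each inner node has even degree in every $F_j$ and positive degree in
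some $F_j$; and
\item[(B)] each inner node of positive degree in $F_j$ is joined in $F_j$ to a
boundary node.
\end{enumerate}
The {\em value} of the sketch is the total length of $F_1,\dots,F_p$ plus
$2p\sum\mst(\nu)$, summed over the inner nodes $\nu$. Its {\em signature}
records the total prize of the inner nodes. It also records, for each $j$, which
boundary nodes are joined in $F_j$, and whether the degree of each boundary node
in $F_j$ is zero, odd, or positive and even. A sketch for the top state is
{\em complete} if its prize is at least $k$ and, for every $j$, the vertices
$x_j'$ and $y_j'$ have odd degree in $F_j$ while the other pendant vertices have
degree zero.

\begin{lemma}
A complete sketch can be converted in polynomial time into a solution of the
$p$-route problem whose length is at most the value of the sketch.
\label{lem-lift}
\end{lemma}
\begin{proof}
Fix $j$. By (A), $x_j'$ and $y_j'$ are the only nodes of odd degree in $F_j$, so
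they are joined in $F_j$. By (B), all edges of $F_j$ lie in this one component.
Let $\nu$ be an inner node of positive degree in $F_j$. An even number of
vertices of $\nu$ have odd degree in $F_j$. We can therefore add each edge of a
minimum spanning tree of $\hat G[\nu]$ once or twice so that all vertices of
$\nu$ get even degree. After doing so for every such $\nu$, we have a connected
multigraph whose odd vertices are $x_j'$ and $y_j'$. An Euler trail gives an
$x_j$-$y_j$ walk through all vertices of these nodes. By (A), every inner node
is covered for some $j$, so the walks collect prize at least $k$. Each spanning
tree is used at most $2p$ times.
\end{proof}

\noindent{\bf Subroutine} Block-Search\\
{\bf Input:} The graph $\hat G$, the pairs, the prizes, the quota $k$ and the
integer $m$.\\
{\bf Output:} A complete sketch.
\begin{enumerate}
\item[(1)] Process the states by increasing $|C|$, keeping for each state and
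signature the sketch of least value found. For a state, try every block
$Z\subseteq C$ such that each component $C'$ of $\hat G[C]-Z$ is adjacent to at
most three sets among $Z$ and the blocks of the state. The component $C'$ and
its adjacent blocks form a {\em child state}.
\item[(2)] Take the nodes of $Z$ as inner nodes. Consider each adjacent pair
formed by a node of $Z$ and either another node of $Z$ or a boundary node. For
each $j$, try putting $0$, $1$ or $2$ copies of a shortest edge between the two
nodes into $F_j$.
\item[(3)] Add a stored sketch of each child state, one child at a time. After
each child, keep only a combination of least value for each signature, where the
nodes of $Z$ are temporarily recorded as if they were boundary nodes.
\item[(4)] Reject the combinations in which a node of $Z$ violates (A) or (B),
and store the others.
\item[(5)] Output a stored complete sketch of least value.
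\end{enumerate}

It remains to prove Theorem~\ref{theo-3}, which we state again.

\begin{restated}{theo-3}
For fixed $p$ and $\delta>0$, the $p$-route problem on planar graphs has a
deterministic polynomial time $(1+\delta)$-approximation algorithm.
\end{restated}
\begin{proof}
Run Subroutine Block-Search with $m=2+\lceil 6p/\delta\rceil$ and apply
Lemma~\ref{lem-lift}. There are $n^{O(m)}$ states and blocks. Only $O(m+p)$
nodes occur in a signature, so the number of signatures is a constant times
$\pi(V(G))+1$. Hence the running time is polynomial.

The parts combined in Steps (2) and (3) share only boundary nodes and nodes of
$Z$. So the signature of a combination, and the outcome of Step (4), depend only
on the signatures of its parts. An inner node of a child keeps its degrees. If
it has positive degree in $F_j$, it is joined in $F_j$ to a boundary node or to
a node of $Z$, and in the latter case Step (4) ensures (B). Thus every stored
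object is a sketch.

Take optimal walks in $\hat G$, of total length $\ell^*$, and let $S$ be the set
of vertices they visit. Then $c(S)\leq\ell^*$. Apply Lemma~\ref{lem-blocks} to
$S$. Extend walk $j$ to $x_j'$ and $y_j'$, and let $F_j$ consist of its edges
between distinct nodes. Replace all edges of $F_j$ between the same two nodes by
one or two copies of a shortest such edge, preserving the parity. By (b) and
(c), this is a complete sketch of value at most
\[
\ell^*+2p\cdot\frac{3\ell^*}{m-2}\leq(1+\delta)\ell^*.
\]

For each block $Z_i$, let $C_i$ be the component of
$\hat G-(Z_0\cup\dots\cup Z_{i-1})$ containing it, so that $C_0=V(\hat G)$. By
(a), $C_i$ and the earlier blocks adjacent to it form a state, $Z_i$ is an
allowed choice for this state in Step (1), and the child states are again of
this form. The nodes in $C_i$ and the edges of $F_1,\dots,F_p$ incident to them
form a sketch for this state. It is the union of the corresponding sketches for
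the children, the nodes of $Z_i$, and one of the edge choices in Step (2). By
induction on $|C_i|$, the subroutine stores a sketch with the same signature and
no larger value. For $i=0$ this gives a complete sketch of value at most
$(1+\delta)\ell^*$.
\end{proof}

\section{Algorithm for minor-free graphs}
\label{sec-alg3}

We use the following embedding theorem of Le.

\begin{lemma}\cite[Theorem 2]{Le26}
Fix $h$. Given a connected $n$-vertex $K_h$-minor-free graph $G$ with edge
lengths and $\gamma\in(0,1)$, one can sample in polynomial time a graph $H$ on
$V(G)$, with edge lengths and of treewidth $O_h(\gamma^{-1}\log n)$, such that
for all $u,v$ we always have $d_H(u,v)\geq d(u,v)$, and
$\mathbb E[d_H(u,v)]\leq(1+\gamma)d(u,v)$.
\label{lem-le}
\end{lemma}

The next lemma is a direct application of the Cut\&Count method \cite{CNP22}.

\begin{lemma}
Fix $p$. On graphs $H$ of treewidth $\tau$ with polynomially bounded positive
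integer lengths and polynomially bounded prizes, the $p$-route problem can be
solved exactly in $2^{O(\tau)}n^{O(1)}$ time with probability at least $1/2$.
\label{lem-tw}
\end{lemma}
\begin{proof}
Compute a tree-decomposition of width $O(\tau)$ \cite{Bod16}. A {\em candidate}
consists, for each $j$, of a set $U_j$ containing $x_j,y_j$ and a multiset $F_j$
of edges of $H[U_j]$ with multiplicities at most two. The odd vertices of $F_j$
must be $x_j$ and $y_j$, or none if $x_j=y_j$. The prize of a candidate is
$\pi(\bigcup_jU_j)$. Call it {\em connected} if every $(U_j,F_j)$ is connected.
By Euler's theorem, we seek a shortest connected candidate of prize at least
$k$. A connected candidate is determined by its set of triples $(j,e,i)$, where
edge $e$ has multiplicity $i\in\{1,2\}$ in $F_j$. Give each possible triple an
independent uniform weight in $\{1,\dots,4p|E(H)|\}$. By the isolation lemma
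\cite{MVV87}, with probability at least $1/2$ a unique optimal candidate has
minimum weight.

For each value of length, prize and weight, count modulo $2$ the candidates
equipped with a partition of each $U_j$ into a left and a right side, such that
$x_j$ is on the left and no edge of $F_j$ joins the sides. A candidate with $q$
components beyond those of the $x_j$ in the graphs $(U_j,F_j)$ is counted $2^q$
times, so only connected candidates contribute. To compute the counts over the
tree-decomposition, it suffices to record for each vertex of a bag and each $j$
whether the vertex is in $U_j$, and if so, its side and the parity of its degree
so far. This gives $5^p$ possibilities per vertex and the stated time.

Among the odd counts with prize at least $k$, take the one of least length and
then least weight. If the isolation succeeds, it comes from the unique candidate
above. A triple belongs to this candidate exactly when forbidding it makes the
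count even.
\end{proof}

\begin{restated}{theo-4}
For fixed $h$, $p$ and $\delta>0$, the $p$-route problem on $K_h$-minor-free
graphs has a randomized polynomial time $(1+\delta)$-approximation algorithm.
\end{restated}
\begin{proof}
Assume $\delta<1$, let $\gamma=\delta/5$ and sample $H$ by Lemma~\ref{lem-le}.
Let $\ell^*$ be the optimal length in $G$. When fixed optimal routes are
measured in $H$, their length increases by a nonnegative amount of expectation
at most $\gamma\ell^*$. So with probability at least $1/2$, the optimum in $H$
is at most $(1+2\gamma)\ell^*$.

A solution of length zero can be detected directly. Otherwise, try each
possibility for the length $\beta$ of the longest edge in an optimal solution in
$H$. Delete the longer edges and round the other lengths up to multiples of
$\gamma\beta/(2p|E(H)|)$. An optimal solution uses each edge at most $2p$ times,
so rounding increases the optimum by a factor at most $1+\gamma$.
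Lemma~\ref{lem-tw} now applies and takes polynomial time, since
$\tau=O(\log n)$. The routes found are no longer in $G$ than in $H$. With
probability at least $1/4$ we thus obtain a solution of length at most
$(1+\gamma)(1+2\gamma)\ell^*\leq(1+\delta)\ell^*$. Repeating and keeping the
shortest feasible output makes the failure probability exponentially small in
the number of repetitions.
\end{proof}

\section{Concluding remarks}
\label{sec-con}

With our constants, the exponent of $n$ in the planar algorithm is
$2^{O(\eps^{-2}\log(1/\eps))}$. We do not know whether the exponent can be made
polynomial in $1/\eps$, or independent of $\eps$. Theorem~\ref{theo-2} makes no
assumption on the graph, so a PTAS for the $p$-route problem for every fixed $p$
in any other class of metrics, such as doubling metrics, would give a PTAS for
orienteering there. Another question is whether the method extends to vertices
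with individual deadlines. There the number of relevant scales of excess is not
bounded by a constant, while Lemma~\ref{lem-group} handles one scale and a
constant number of sections.

\end{document}
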